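\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,geometry,enumitem,hyperref}

\newcommand{\CC}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\om}{\omega}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\ddc}{dd^c}
\newcommand{\ome}{\omega_{\rm euc}}
\newcommand{\omc}{\omega_{\rm cone}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\newtheorem*{mthm}{Main Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[KE metrics along singular divisors]{Kähler-Einstein metrics with conic singularities along singular divisors}
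\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Kähler-Einstein metrics on compact Kähler klt pairs are conic wherever the divisor has normal crossings, and we determine them up to quasi-isometry at the general point of any codimension two singularity of the divisor. On a surface, this describes the metric near every point, for all divisors and all angles. Logarithmic factors appear at critical angles. The proofs are local.
\end{abstract}

\maketitle

\section*{Introduction}

Let $(X,\om_X)$ be a compact normal Kähler space of dimension $n$, and let $D=\sum(1-\beta_k)D_k$, with $\beta_k\in(0,1)$, be a divisor such that $(X,D)$ is klt. A \textit{Kähler-Einstein metric} for $(X,D)$ is a positive current $\om=\om_X+\ddc\vp$, with $\vp$ bounded, which is a Kähler metric on $X_{\rm reg}\setminus\Supp(D)$ and satisfies
\[\Ric\om=\mu\om+2\pi[D]\]
on $X_{\rm reg}$ for some $\mu\in\R$. Here $\ddc=i\partial\bar\partial$. For a $(1,0)$-form $\alpha$ we write $|\alpha|^2=i\alpha\wedge\bar\alpha$. The notation $A\lesssim B$ means $A\le CB$, and $A\asymp B$ means $A\lesssim B\lesssim A$. At a point where $\Supp(D)=(z_1\cdots z_d=0)$, one says that $\om$ has \textit{conic singularities} if
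\[\om\asymp\omc:=\sum_{k\le d}|z_k|^{2\beta_k-2}|dz_k|^2+\sum_{k>d}|dz_k|^2 .\]
This holds for simple normal crossing divisors \cite{JMR,GP,DS}. Guenancia \cite{Gue} proved it for normal crossing divisors on projective manifolds.

Two questions remain: whether projectivity is needed, and what replaces $\omc$ when the branches of $D$ are tangent, singular, or too numerous. To answer the second one, suppose that $X$ is smooth and let $Z$ be a submanifold of codimension two. On a dense open subset of $Z$, the divisor is \textit{equisingular} in the sense of Definition \ref{def:eq}. This provides coordinates $(x,y,z)\in\CC\times\CC\times\CC^{n-2}$ with $Z=(x=y=0)$, and weights $p,q\ge1$ which are read off from Newton polygons. The branches of $D$ are then either horizontal, $y=y_j(x,z)=O(|x|^{q/p})$, or vertical, $x=x_j(y,z)=o(|y|^{p/q})$. The germ has one of three types: product, stable or critical.

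Set $\nu=1/2$ for the critical type and $\nu=0$ otherwise. Let $f_k$ be an equation of $D_k$, and let $|f|=\prod|f_k|^{1-\beta_k}$. Define $\rho>0$ by $|x|^2\rho^{-2p}+|y|^2\rho^{-2q}=1$, and put $\ell=-\log\rho$. Fix $R_0$ such that all $|y_j|\le\frac12R_0|x|^{q/p}$. At each point, let $y_*$ be a horizontal branch minimizing $|y-y_j|$ and $x_*$ a vertical branch minimizing $|x-x_j|$; take $0$ if there is no such branch. The model metric is
\[
\om_D:=|dz|^2+
\begin{cases}
\ell^{\nu}\,|x|^{\frac2p-2}|dx|^2+\ell^{-\nu}\,\dfrac{|x|^{2-\frac2p}}{|f|^2}\,|d(y-y_*)|^2&\text{if }|y|\le R_0|x|^{q/p},\\[4mm]
\ell^{-\nu}\,|y|^{\frac2q-2}|dy|^2+\ell^{\nu}\,\dfrac{|y|^{2-\frac2q}}{|f|^2}\,|d(x-x_*)|^2&\text{otherwise.}
\end{cases}
\]

\begin{mthm}
Let $(X,D)$ be a compact Kähler klt pair and let $\om$ be a Kähler-Einstein metric for $(X,D)$. Let $o\in X$ be a smooth point or a quotient singularity. In the latter case, the statements are to be read on the local uniformizing cover.
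\begin{enumerate}
\item[$(i)$] If $D$ has normal crossing support at $o$, then $\om$ has conic singularities near $o$.
\item[$(ii)$] If $D$ is equisingular at $o$, then $\om\asymp\om_D$ near $o$.
\end{enumerate}
If $\dim X=2$, then $(ii)$ applies at every point of $X$.
\end{mthm}

In dimension two, the local quasi-isometry class of $\om$ therefore depends only on the analytic germ of $(X,D)$. Compactness is used only to know that $\om$ is a Kähler current. Both assertions hold for every local solution with this property (Theorem \ref{thm:local}), and they fail without it.

Beyond normal crossings, the closest results concern Ricci-flat metrics on surfaces. De Borbon and Spotti \cite{dBS} obtained precise asymptotics when all the singular points of $D$ are isomorphic to vertices of polyhedral Kähler cones, and proposed a conjectural picture for the other germs. De Borbon and Edwards \cite{dBE} constructed particular local metrics along concurrent lines and cuspidal curves in the unstable range of angles, which belongs to our product type. They left open the semistable case, which is our critical type. Assertion $(ii)$ is less precise than an asymptotic expansion, but it covers all curve singularities, all angles and all solutions, with parameters. For $D=0$, assertion $(i)$ is the orbifold regularity of \cite{LiT,GPP}. Related results on tangent cones can be found in \cite{HS,CS,Kar}.

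One would like the quasi-isometry class to be an invariant of the germ in every dimension. We do not prove this for arbitrary singularities of codimension three or more. We do obtain it for germs that carry one solution with bisectional curvature bounded above (Corollary \ref{cor:nc}).

The argument of \cite{Gue} passes to a global finite cover, which requires $X$ to be algebraic and the crossings to be normal. We argue locally instead, in four steps:
\begin{enumerate}[label=\textit{Step \arabic*.},leftmargin=*]
\item Treat the smooth points of $D$ by tangential difference quotients.
\item Prove a Schwarz lemma across subsets of codimension two. This gives $(i)$.
\item Construct Hermitian metrics comparable to $\om_D$ whose curvature near $Z$ is essentially $O(\rho^{-2}\ell^{-3/2})$.
\item Absorb this curvature by estimating Green potentials of $\om$ scale by scale. This gives $(ii)$.
\end{enumerate}
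The last section works out the case of the cusp $y^2=x^3$, where all three types occur.

\section{Equisingular divisors}

Throughout, $U$ is a neighborhood of $0\in\CC^n$, which we shrink freely, and $(U,D)$ is a klt pair. This means that $|f|^{-2}\in L^r(U)$ for some $r>1$.

\subsection{Adapted coordinates}
We give the weights $p,q,0$ to $x,y,z$, and we write $Z=(x=y=0)$.

\begin{defi}\label{def:eq}
The divisor $D$ is \textit{equisingular} at $0$ if there are coordinates and weights $p,q>0$ with the following properties.
\begin{enumerate}
\item[$a.$] $\Supp(D)$ is a finite union of branches $y=y_j(x,z)=O(|x|^{q/p})$ and $x=x_j(y,z)=o(|y|^{p/q})$. For some $N$, the $y_j$ are holomorphic in $(x^{1/N},z)$ and the $x_j$ are holomorphic in $(y^{1/N},z)$. The difference of two $y_j$ (resp.\ two $x_j$) is a power of $x$ (resp.\ $y$) times a unit.
\end{enumerate}
Each determination counts as a branch and inherits the coefficient $a_j$ of its component. Let $\lambda_1(z),\dots,\lambda_m(z)$ be the distinct limits of the $y_j/x^{q/p}$ as $x\to0$. Let $c_i$ be the total coefficient of the branches with limit $\lambda_i$, and $c_\infty$ that of the vertical branches. The \textit{initial divisor} $D_0$ is defined by $|f_0|=|x|^{c_\infty}\prod|y-\lambda_ix^{q/p}|^{c_i}$.
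\begin{enumerate}
\item[$b.$] We have $p(1-c_\infty)+q(1-\sum c_i)=2$. Every irreducible weighted homogeneous curve $\Gamma$ in a slice $z=\rm const$, with coefficient $c_\Gamma\ge 0$ in $D_0$, satisfies
\begin{equation}\label{eq:ss}\deg(\Gamma)\,(1-c_\Gamma)\ge1 .\end{equation}
\item[$c.$] Either $\Supp(D_0)\subset(xy=0)$ (\textit{product type}), or all the inequalities \eqref{eq:ss} are strict (\textit{stable type}), or $p(1-c_\infty)=1$ and $m\ge2$ (\textit{critical type}).
\end{enumerate}
\end{defi}

By \eqref{eq:ss}, we have $p,q\ge1$ and $c_\Gamma<1$. In the product type, equality holds for both axes. The weighted set $\{\lambda_i\}$ is invariant under multiplication by $e^{2\pi iq/p}$, so $q/p$ is rational in the other two types.

\begin{prop}\label{prop:eq}
Let $Z\subset U$ be a submanifold of codimension two. Then $D$ is equisingular at every point of a dense open subset of $Z$. In particular, every klt germ $(\CC^2,D)$ is equisingular.
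\end{prop}

\begin{proof}
The condition is open, so it suffices to find one such point in any given open subset of $Z$. We minimize Li's normalized volume \cite{Li} among monomial valuations; compare \cite{dBS}.

Take a polydisc chart with $Z=(x=y=0)$. Let $v_{p,q}(f_k)$ be the least weighted degree of a monomial in $x,y$ occurring in $f_k$. The function
\[A(p,q)=p+q-\sum(1-\beta_k)v_{p,q}(f_k)\]
is convex and homogeneous. Integrating $|f|^{-2r}$ over $\{|x|<t^p,|y|<t^q\}$ and letting $t\to0$ gives $A\ge(1-1/r)(p+q)$. So $pq$ has a unique maximum point on $\{A\le2\}$. There $A=2$, and $A^2/pq$ is minimal.

Let $D_0$ be the divisor of the initial forms for these weights. The right partial derivatives of $A$ are $1-c_{(x=0)}$ and $1-c_{(y=0)}$. Minimality thus gives \eqref{eq:ss} for both axes. Hence $1\le p,q\le C$, and the initial forms have bounded degree, independently of the chart. By convexity, $(p,q)$ is determined by the monomials occurring in these forms. So only finitely many $(p,q)$ arise, and we may choose the chart for which $pq$ is largest.

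Near a general point of $Z$, the other components of $D_0$ are distinct curves $\Gamma=(y^k=\lambda(z)x^l)$, with $k,l$ coprime. If $k,l\ge2$, then $\deg\Gamma\ge p+q$ and $c_\Gamma\deg\Gamma\le p+q-2$, so \eqref{eq:ss} holds strictly. If $k=1$ or $l=1$, a weighted homogeneous change of coordinates turns $\Gamma$ into an axis and preserves $v_{p,q}$. By our choice of chart, $(p,q)$ is still the maximum point, so \eqref{eq:ss} holds.

If equality holds for some $\Gamma$, we arrange in the same way that $\Gamma=(x=0)$. If then $m=1$, we replace $y$ by $y-\lambda_1x^{q/p}$, noting that $q/p$ is an integer unless $\lambda_1=0$. This gives $b$ and $c$.

Finally, divide $f_k$ by a power of $x$. At a general point of $Z$, the result is a unit times a Weierstrass polynomial in $y$, whose discriminant is a power of $x$ times a unit. The roots are therefore holomorphic in $(x^{1/N},z)$. Moving to a general point again, we invert the roots of order less than $q/p$ and obtain $a$.
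\end{proof}

\subsection{Charts}\label{sec:charts}
Assume that $D$ is equisingular. We call \textit{clusters} the components of $D_0$. In the critical type, $(x=0)$ always counts as a cluster: if there is no vertical branch, we add $x=0$ with coefficient $0$.

Write $(x,y)=(e^{ps},e^{qs}\zeta)$. We cover $U\setminus Z$ by finitely many multivalued charts $(s,\xi,z)$ with $|\xi|$ small. They are given either by $\xi=\zeta-\lambda(z)$ or by $(x,y)=(e^{ps}\xi,e^{qs})$. In a \textit{cluster chart}, $(\xi=0)$ is a cluster. The other charts stay away from the clusters. In all of them $\rho\asymp|e^s|$.

In a cluster chart, the branches are graphs $\xi=\xi_j(s,z)$, $j\ge1$, with total coefficient $c<1$. By $a$, there are $\ep_0,N>0$ such that
\begin{equation}\label{eq:br}
|\xi_j|+|\nabla_{s,z}\xi_j|\lesssim\rho^{\ep_0},\qquad \rho^N+|\nabla_{s,z}(\xi_i-\xi_j)|\lesssim|\xi_i-\xi_j|\quad(i\ne j).
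\end{equation}
Set $W=\prod|\xi-\xi_j|^{-a_j}$ in a cluster chart, and $W=1$ in the other charts. By $b$,
\begin{equation}\label{eq:vol}
|f|^{-2}dV\asymp\rho^4W^2\,dV(s,\xi,z).
\end{equation}
In a cluster chart $1\lesssim W\le\max_j|\xi-\xi_j|^{-c}$. So $W^2$ is bounded in $L^r(d\xi)$ for some $r>1$, uniformly in $(s,z)$. It also follows that
\begin{equation}\label{eq:low}
\om_D^n\asymp|f|^{-2}dV,\qquad \om_D\gtrsim\ell^{-1/2}\big(|dz|^2+\rho^{2-2p}|dx|^2+\rho^{2-2q}|dy|^2\big).
\end{equation}

\section{Metrics with conic singularities}

\subsection{The local equation}
We consider $\om=\ddc\vp$, where $\vp$ is a bounded psh function on $U$ solving
\[(\ddc\vp)^n=e^{F-\mu\vp}|f|^{-2}dV\leqno{\rm(MA)}\]
with $F$ smooth. We assume that
\[\om\ge\pi^*\ome\leqno{\rm(P)}\]
for a holomorphic map $\pi:U\to\CC^N$ such that $\pi^{-1}(0)=\{0\}$ and $\pi$ is an immersion outside an analytic set of codimension at least two. Any Kähler current satisfies (P).

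\begin{theo}\label{thm:local}
Let $\om$ satisfy {\rm(MA)} and {\rm(P)}. If $D$ has normal crossing support, then $\om\asymp\omc$ near $0$. If $D$ is equisingular at $0$, then $\om\asymp\om_D$ near $0$.
\end{theo}

Condition (P) cannot be dropped, as a variant of B\l ocki's example \cite{Bl} shows. The function $\vp=|z_1|^\beta(1+|z_2|^2)$ solves (MA) for $D=(1-\beta)(z_1=0)$, with $\mu=0$ and $F$ constant. It is not conic, since $\vp_{2\bar2}=|z_1|^\beta$.

\subsection{Previous results}
We write $\Delta=\tr_\om\ddc$. We will use the following results.

\begin{theo}[{\cite[Theorem 1.2]{C+}}]\label{thm:pos}
Let $(X,\om_X)$ be a compact normal Kähler space. Let $\om=\om_X+\ddc\vp$ be a positive current, with $\vp$ bounded, and smooth on $X_{\rm reg}$ outside a divisor. Assume that $\om^n=e^F\om_X^n$ with $F\in L^1$ and $e^F\in L^r$ for some $r>1$, and that $\Ric\om\ge-C(\om+\om_X)$ as currents on $X_{\rm reg}$. Then $\om\gtrsim\om_X$. This applies in particular to Kähler-Einstein metrics of klt pairs.
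\end{theo}

\begin{theo}[{\cite{Ko1}, \cite[Lemma 1.2]{Ko2}}]\label{thm:kol}
Let $B$ be a ball and let $0\le g\in L^r(B)$, $r>1$. There is a psh function $\psi\in C^0(\bar B)$, vanishing on $\partial B$, with $(\ddc\psi)^n=g\,dV$ and $\|\psi\|_\infty\le C\|g\|_{L^r}^{1/n}$. If $g\,dV=E^n\om^n$, with $E\ge0$, on an open set where $\om$ is a Kähler metric, then $\Delta\psi\ge nE$ on that set.
\end{theo}

\begin{theo}[\cite{Tro,LuT}]\label{thm:tro}
Let $\theta_i\in(0,1)$ be attached to at least three points of $\PP^1$, with $0<2-\sum(1-\theta_i)<2\min\theta_i$. There is a unique conformal metric of curvature $1$ with cone angles $2\pi\theta_i$ at these points. The first nonzero eigenvalue of its Laplacian is greater than $2$.
\end{theo}

We also need the Chern-Lu inequality. Let $h$ be a Hermitian metric on the tangent bundle, not necessarily Kähler, and let $\eta_1,\eta_2\ge0$ be $(1,1)$-forms. If $\Ric\om\ge-\eta_1$, and $i\Theta(h)\le\eta_2\otimes{\rm Id}$ in the sense of Griffiths, then
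\begin{equation}\label{eq:CL}\Delta\log\tr_\om h\ge-\tr_\om(\eta_1+\eta_2).\end{equation}
This is the Bochner inequality for the holomorphic section ${\rm Id}$ of $(T^*,\om^{-1})\otimes(T,h)$. It was applied to conic metrics in \cite{JMR,DS,dBS}. Strict positivity is used to localize it in \cite{GPP}.

\section{A local Schwarz lemma}

We begin with a mean value inequality. It is proved by comparison with an auxiliary Monge-Ampère equation, in the spirit of \cite{GPS}.

\begin{lemm}\label{lem:mv}
Let $B'\Subset B$ be balls, $H=(G=0)$ a hypersurface defined near $\bar B$, and $\Lambda\ge1$. Let $\om$ be a Kähler metric on $B\setminus H$ with $\om\ge\Lambda^{-1}\ome$ and $\|\om^n/dV\|_{L^r}\le\Lambda$, where $r>1$. Let $w\ge0$ be bounded and continuous on $B\setminus H$. Assume that on $\{w>0\}$ it is smooth and satisfies $\Delta w\ge-\Lambda w$. Then
\[\sup_{B'}w\le C\Lambda^N\int_Bw\,dV,\]
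where $C$ and $N$ depend only on $n,r,B',B$.
\end{lemm}

\begin{proof}
Fix $1<r'<r$ and define $k$ by $n/k=1/r'-1/r$. Let $\chi\in C_c^\infty(B)$ be a cut-off function equal to $1$ on $B'$. Put $v=\chi^{4k}w^2$ and $M=\sup v$. By Cauchy-Schwarz, $\Delta v\ge-E$ on $\{v>0\}$, where $E=C\Lambda\chi^{4k-2}w^2$.

Let $\psi$ be given by Theorem \ref{thm:kol} for the measure $E^n\om^n$. Apply the maximum principle to $v+\psi+\ep\log|G|$ on $\{v>0\}$ and let $\ep\to0$. With Hölder's inequality, this gives $M\le\|\psi\|_\infty\le C\Lambda\|E\|_{L^k}$. Since $E^k=(C\Lambda)^kv^{k-1/2}w$, we obtain $M^{1/2}\le(C\Lambda^2)^k\int_Bw\,dV$.
\end{proof}

From now on, $\om$ satisfies (MA) and (P).

\begin{lemm}\label{lem:sm}
On the open set where $\pi$ is an immersion, $\om$ is smooth outside $\Supp(D)$ and conic near the smooth points of $\Supp(D)$.
\end{lemm}

\begin{proof}
Locally $\om\gtrsim\ome$, so $\om\wedge\ome^{n-1}\lesssim\om^n$. Thus $\vp$ has locally bounded Laplacian outside $\Supp(D)$. The right-hand side of (MA) is then Hölder continuous there, so $\vp$ is $C^{2,\alpha}$ by \cite[Theorem 1.1]{Wan}, hence smooth.

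Now let $D=(1-\beta)(z_1=0)$, and fix $k\ge2$. As in \cite{BT}, we use difference quotients. Let $\vp_\delta(z)$ be the mean of $\vp(z+\delta e^{i\theta}e_k)$ over $\theta$, and let $w=1+\delta^{-2}(\vp_\delta-\vp)\ge1$. Set $K=F-\mu\vp$. Translation by a vector $v$ tangent to $D$ preserves $|z_1|$, so the arithmetic-geometric mean inequality gives
\[\Delta\big(\vp(\cdot+v)\big)\ge ne^{(K(\cdot+v)-K)/n}\ge\Delta\vp+K(\cdot+v)-K .\]
Averaging yields $\Delta w\ge-Cw$, with $C$ independent of $\delta$. For a test function $\chi$, we have $\int\chi(\vp_\delta-\vp)dV=\int\vp(\chi_\delta-\chi)dV=O(\delta^2)$. Each $w$ is bounded, so Lemma \ref{lem:mv} bounds $w$ independently of $\delta$.

Hence $\vp_{k\bar k}\le C$ for all $k\ge2$. By Cramer's rule and (MA), $\tr_\om|dz_1|^2\lesssim|z_1|^{2-2\beta}$. So $\tr_\om\omc$ is bounded, and we conclude since $\om^n\asymp\omc^n$.
\end{proof}

\begin{prop}\label{prop:sch}
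Let $Z\subset U$ be analytic of codimension at least two. Let $H=(G=0)$, with $|G|\le1/2$, be a hypersurface containing $Z$ outside which $\om$ is a Kähler metric. There is $\delta_0>0$, unchanged when $U$ is shrunk, with the following property. Let $u$ be continuous on $U\setminus H$ and bounded above near each point of $U\setminus Z$. If
\[\Delta u\ge-C|G|^{-\delta_0}\quad\text{and}\quad u\le-N\log|G|\qquad\text{on }U\setminus H\]
for some $C,N>0$, then $u$ is bounded above near $0$.
\end{prop}

\begin{proof}
Choose $\delta_0$ such that $|G|^{-n\delta_0}\om^n$ has density in $L^{r'}$ for some $r'>1$. On a ball $B$ around $0$, Theorem \ref{thm:kol} gives a bounded continuous $\psi$ with $\Delta\psi\ge|G|^{-\delta_0}$.

For $\ep$ small, $\chi=(\ep-|\pi|^2)_+$ has compact support in $B$. By (P), $\Delta\log\chi\ge-C\chi^{-2}$ where $\chi>0$. Set
\[V=\Big(u+A\psi+\frac{2N}{\delta_0}\log\chi-M\Big)_+ ,\]
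with $A$ so large that $\Delta(u+A\psi)\ge|G|^{-\delta_0}$. On $\{V>0\}$ we have $\chi^{-2}\le Ce^{-M\delta_0/N}|G|^{-\delta_0}$. So for $M$ large, $V$ is subharmonic on $B\setminus H$. It vanishes outside a compact set $K\subset B$. We will show that $V=0$.

Let $v=\log|G|^2$, which is pluriharmonic off $H$. Let $\chi_T=\vartheta(v/T)$, where $\vartheta$ is smooth and increasing, $\vartheta=0$ on $(-\infty,-2]$ and $\vartheta=1$ on $[-1,\infty)$. Let $v_T=T\Gamma(v/T)$, where $\Gamma$ is smooth and convex, constant near $-\infty$, equal to the identity on $[-1/2,\infty)$, and $\Gamma''>0$ on $[-2,-1]$. Then
\[|\Delta\chi_T|\,\om^n\le CT^{-1}\mathfrak m_T,\qquad\mathfrak m_T:=\ddc v_T\wedge\om^{n-1}.\]
As $T\to\infty$, $v_T$ decreases to $v$. By the monotone convergence theorem for Monge-Ampère products with one unbounded factor \cite[III.4.5, III.4.9]{Dem}, $\mathfrak m_T$ converges weakly to $\mathfrak m=2\pi[{\rm div}\,G]\wedge(\ddc\vp)^{n-1}$. This is a combination of the Monge-Ampère measures of the bounded psh function $\vp$ on the components of $H$. Such measures do not charge proper analytic subsets, so $\mathfrak m(Z)=0$.

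Let $K'$ be a compact neighborhood of $Z\cap K$. The function $V$ is bounded outside $K'$, and $V\le CT$ on the support of $\Delta\chi_T$. Therefore
\[\limsup_{T\to\infty}\int\chi_T\,\Delta V\,\om^n=\limsup_{T\to\infty}\int V\Delta\chi_T\,\om^n\le C\,\mathfrak m(K').\]
The right-hand side is arbitrarily small. So $V\ge0$ is harmonic on the connected set $B\setminus H$. It vanishes somewhere, hence everywhere.
\end{proof}

\begin{coro}\label{cor:nc}
The following assertions hold near $0$.
\begin{enumerate}
\item[$a.$] $\om\gtrsim\ome$, and $\Ric\om\ge-C\om$ outside $\Supp(D)$.
\item[$b.$] If $D$ has normal crossing support, then $\om\asymp\omc$.
\item[$c.$] Let $\om'=\ddc\vp'$ also satisfy {\rm(MA)} and {\rm(P)} for $D$, possibly with other $F,\mu,\pi$. If its bisectional curvature is bounded above, then $\om\asymp\om'$.
\end{enumerate}
\end{coro}

\begin{proof}
Let $Z$ be the union of the singular locus of $\Supp(D)$ and of the locus where $\pi$ (or $\pi'$) is not an immersion. Let $G$ vanish on $Z\cup\Supp(D)$. By the Nullstellensatz, $\om\ge|G|^N\ome$ for some $N$.

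Off $H$ we have $\Ric\om=\mu\om-\ddc F$. By \eqref{eq:CL}, Proposition \ref{prop:sch} applies to $u=\log\tr_\om\ome+C\sum|z_k|^2$. This proves $a$. By $a$, \eqref{eq:CL} and Lemma \ref{lem:sm}, the proposition also applies to $\log\tr_\om\omc$ and to $\log\tr_\om\om'+C\vp'$. In both cases the volume forms are comparable, which proves $b$ and $c$.
\end{proof}

\section{The model metrics}

In this section $D$ is equisingular at $0$, and we use the charts of \S\ref{sec:charts}.

\subsection{The initial divisor}
Let $T^v=\ker dz$.

\begin{lemm}\label{lem:mod}
There are $\kappa\in(0,1)$, $N>0$ and a smooth Hermitian metric $h^v$ on $T^v$, defined outside $Z$ and the clusters, such that $h^v\asymp\om_{D_0}|_{T^v}$ and the following hold in each cluster chart.
\begin{enumerate}
\item[$a.$] Where $\ell|\xi|^\kappa$ is small,
\[h^v=\big(1+O(\ell|\xi|^\kappa)\big)\,|e^s|^2\big(A|ds|^2+B|\xi|^{-2c}|d\xi|^2\big).\]
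Here $A=A_0(z)\tau^{\pm\nu}$, $B=B_0(z)\tau^{\mp\nu}$ and $\tau=\tau_0(z)-\tau_1(z)\re s$. The functions of $z$ are smooth, and $A_0,B_0,\tau_1>0$. The lower sign is for the cluster $(x=0)$.
\item[$b.$] On each slice $z=\rm const$, the curvature of $h^v$ is bounded in absolute value by
\[C\ell^{-3/2}\big(|ds|^2+|\xi|^{2\kappa-2}|d\xi|^2\big).\]
\item[$c.$] The matrix of $|e^s|^{-2}h^v$, its inverse, and its derivatives of order at most two in $(s,\xi,z)$ are $O(\ell^N|\xi|^{-N})$.
\end{enumerate}
In the other charts, $b$ and $c$ hold without the powers of $|\xi|$.
\end{lemm}

\begin{proof}
\textit{Product type.} Take the flat metric $h^v=|d(x^{1/p})|^2+|d(y^{1/q})|^2$.

\medskip
\textit{Stable type.} We use Panov's polyhedral Kähler cones \cite{Pan}. Write $q/p=l/k$ in lowest terms. The weighted homogeneous curves $\Gamma$ of a slice are parametrized by $y^k/x^l\in\PP^1$. Set $\theta_\Gamma=\deg(\Gamma)(1-c_\Gamma)/kq\in(0,1]$. By Definition \ref{def:eq},
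\[2-\sum(1-\theta_\Gamma)=2/kq<2\min\theta_\Gamma .\]
This forces $\theta_\Gamma<1$ for at least three curves, and Theorem \ref{thm:tro} gives a spherical metric. Let $w$ be its developing map.

Let $\Omega=dx\wedge dy/f_0$ and $\mathcal E=px\partial_x+qy\partial_y$. Define multivalued functions by $\Phi_1^2\,dw=\iota_{\mathcal E}\Omega$ and $\Phi_2=w\Phi_1$. The monodromy of $(\Phi_1,\Phi_2)$ is unitary, and $d\Phi_1\wedge d\Phi_2=\Omega$. So $h^v=|d\Phi_1|^2+|d\Phi_2|^2$ is a flat metric on each slice.

In a chart centered on $\Gamma$, the form $\iota_{\mathcal E}\Omega$ is $e^{2s}\xi^{-c}d\xi$ times a unit. After a rotation, $w$ is $\xi^{1-c}$ times a unit. Hence
\[\Phi_1=e^su_1(\xi,z),\qquad\Phi_2=e^s\xi^{1-c}u_2(\xi,z),\]
where $u_1,u_2$ are holomorphic units in $\xi$. All the assertions follow, with $\kappa\le\min(c,1-c)$ for each cluster, once we know that $u_1,u_2$ are smooth in $z$.

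To see this, fix the cone points by a smooth family of diffeomorphisms that are translations near these points. Liouville's equation then becomes a smooth family of maps $W^{2,r}\to L^r$, for $r>1$ close to $1$. Its linearization has index zero, and it is injective by Theorem \ref{thm:tro}. By the implicit function theorem and elliptic regularity, the metric is jointly smooth away from the cone points, and so is $w$. Cauchy's formula extends the smoothness of $u_1,u_2$ across $\xi=0$.

\medskip
\textit{Critical type.} Here $\sum c_i=1-1/q\in(0,1)$. Let $P(\zeta)=\prod(\zeta-\lambda_i)^{-c_i}$. It has a primitive $S_i=(\zeta-\lambda_i)^{1-c_i}\cdot(\text{unit})$ near $\lambda_i$. Near $\infty$ it has a primitive $S_\infty=q\zeta P\cdot(1+O(1/\zeta))$, where the last factor is holomorphic in $1/\zeta$. The functions $S_i\bar P$ and $S_\infty\bar P$ are single-valued local solutions of
\[\partial\varsigma/\partial\zeta=|P|^2 .\]
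Patch them by cut-off functions. The error is smooth and compactly supported, and we correct it by convolution with $1/\pi\bar\zeta$. This gives the unique solution $\varsigma$ on $\CC\setminus\{\lambda_i\}$ such that $\varsigma-S_i\bar P$ is bounded near $\lambda_i$ and $\varsigma-S_\infty\bar P\to0$ at $\infty$. These differences are antiholomorphic.

Put $\sigma=\varsigma/\bar P$. It has the same unitary monodromy as $P$, and $\partial\sigma/\partial\zeta=P$. So locally $\sigma=S-\bar g$, where $S$ is any primitive of $P$ and $g$ is holomorphic. The form $|dg|^2$ is globally defined. With $S=S_i$, resp.\ $S=S_\infty$, we get
\begin{equation}\label{eq:g}
g=(\zeta-\lambda_i)^{c_i}\,u_i(\zeta),\qquad\text{resp.}\qquad g=\zeta^{-1/q}\,u_\infty(1/\zeta),
\end{equation}
with $u_i,u_\infty$ holomorphic. We claim that $dg\not\equiv0$. Otherwise $\sigma/P$ would be an entire function, equivalent to $q\zeta$ at infinity and vanishing at every $\lambda_i$. This is impossible because $m\ge2$.

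Thus $M=\frac4\pi\int_\CC|g'|^2dA$ is positive and finite. In the coordinates $(s,\zeta)$, set
\[t=-qM\re s-\frac4\pi\int_\CC\log|\zeta-\zeta'|\,|g'(\zeta')|^2dA(\zeta').\]
On each slice, $\ddc t=-2|dg|^2$. With $g$ as in \eqref{eq:g}, the function $t+2|g|^2+qM\re s$ is harmonic in $\zeta$ near $\lambda_i$. Likewise $t+2|g|^2+M\log|y|$ is harmonic in $1/\zeta$ near $\infty$. In particular $t\asymp\ell$. Writing $X=x^{1/p}=e^s$, we define
\[h^v=t^{1/2}|dX|^2+t^{-1/2}|\alpha|^2,\qquad\alpha=XP\,d\zeta+\sigma\,dX=d(XS)-\bar g\,dX .\]
By uniqueness, $\varsigma$ commutes with multiplication by $e^{2\pi iq/p}$. So $h^v$ does not depend on the determination of $s$.

Near $\zeta=\infty$, put $Y=y^{1/q}$. Since $d\zeta=q\zeta(dY/Y-dX/X)$, we have, up to a constant of modulus one,
\[\alpha=q\big(1+O(|\zeta|^{-1})\big)dY+O\big(|\zeta|^{1/q-1}+|\zeta|^{-1/q}\big)dX .\]
Hence $h^v\asymp t^{1/2}|dX|^2+t^{-1/2}|dY|^2$ for $|\zeta|\ge R_0$. For $|\zeta|\le R_0$ the function $\sigma$ is bounded, so $h^v\asymp t^{1/2}|dX|^2+t^{-1/2}|XP\,d\zeta|^2$. This proves $h^v\asymp\om_{D_0}|_{T^v}$.

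In the chart around $(x=0)$, we have $X=Y\xi^{1-c_\infty}$ and $\zeta=\xi^{-q/p}$. Assertions $a$ and $c$ now follow from the local expressions of $\sigma$, $\alpha$ and $t$. The holomorphic and harmonic functions in these expressions are smooth in $z$. Indeed, once the explicit singular terms are subtracted, they are potentials of compactly supported densities that are smooth in $(\zeta,z)$.

It remains to prove $b$. In the holomorphic coframe $(dX,d(XS))$ of a slice, $h^v$ has determinant $1$, so its curvature is trace free. The subbundle $\ker dX$ has metric $t^{-1/2}$, and the quotient has metric $t^{1/2}$. The second fundamental form is given by $d\bar g$, with values in a trivial line bundle with metric $t^{-1}$. By the Gauss-Codazzi equations, the diagonal entries of the curvature in an adapted unitary frame are
\[\pm\Big(\frac12\ddc\log t+\frac{|dg|^2}t\Big)=\mp\frac{|\partial t|^2}{2t^2}.\]
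Up to factors of modulus one, the other entries are $t^{-3/2}\partial t\wedge d\bar g$ and its conjugate. So the curvature is bounded by $Ct^{-3/2}(|\partial t|^2+|dg|^2)$. The local expressions of $g$ and $t$ then give $b$.
\end{proof}

\subsection{Separating the branches}
Let $G=xy\prod f_k\prod(y-\lambda_ix^{q/p})$ and $H=(G=0)$. Let $\delta_0$ be given by Proposition \ref{prop:sch}. Set
\[\Psi=|x|^{\kappa/p}+|y|^{\kappa/q}+\sum_i|y-\lambda_ix^{q/p}|^{\kappa/q},\qquad\gamma=\frac{\ddc\Psi}{\Psi}=\ddc\log\Psi+|\partial\log\Psi|^2 .\]
Then $\Psi\asymp\rho^\kappa$, and $\log\Psi$ is psh. For $Q$ holomorphic, $\ddc|Q|^\delta=\frac{\delta^2}4|Q|^\delta|dQ/Q|^2$. It follows that
\begin{equation}\label{eq:gam}
\gamma+|dz|^2\gtrsim|ds|^2+|\xi|^{2\kappa-2}|d\xi|^2
\end{equation}
off $H$, where the power of $|\xi|$ is omitted outside the cluster charts.

\begin{prop}\label{prop:u}
There is a continuous function $u=\log\tr_\om\om_D+O(1)$ on $U\setminus H$ such that
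\begin{equation}\label{eq:u}\Delta u\ge-C\ell^{-3/2}\tr_\om\gamma-C|G|^{-\delta_0}.\end{equation}
\end{prop}

\begin{proof}
We construct one metric away from the branches and one near each branch. We then glue their traces by a maximum, following Richberg \cite{Ric}. Put $\eta=\ell^{-3/2}\gamma+\rho^{-\delta_0}|dz|^2$, and let $0<\ep\le\ep_0/2$ be a constant to be chosen.

\medskip
\textit{The outer metric.} Let $\chi$ be a cut-off function with small support, equal to $1$ near $0$. The common kernel of $ds$ and $d\zeta-\sum\chi(|\zeta-\lambda_i|)d\lambda_i$ is a complement of $T^v$, and it extends across $(x=0)$. We shrink the cluster charts so that it is given by $ds=d\xi=0$ in each of them. Let $h_0=h^v\oplus|dz|^2$ for this splitting.

The second fundamental form of $T^v$ vanishes in the cluster charts. Elsewhere its coefficients, and those of its covariant derivative, have norm $O(\rho\ell^{N'})$ for some $N'$. Consider the region $|\xi|\gtrsim\rho^\ep$ of the cluster charts, together with the other charts. By Lemma \ref{lem:mod}.$c$, the coefficients of $\Theta(h^v)$ are $O(\rho^{-N'\ep})$ there, with $N'$ independent of $\ep$. So the terms of $\Theta(h^v)$ containing $dz$ or $d\bar z$ are bounded by
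\[C\rho^{N'\ep}\big(|ds|^2+|d\xi|^2\big)+C\rho^{-3N'\ep}|dz|^2 .\]
We fix $\ep$ with $3N'\ep\le\delta_0$. By Lemma \ref{lem:mod}.$b$ and \eqref{eq:gam}, we get $i\Theta(h_0)\le C\eta\otimes{\rm Id}$ on this region.

\medskip
\textit{The inner metrics.} In a cluster chart, set for $j\ge1$
\[h_j=|dz|^2+|e^s|^2\big(A|ds|^2+BW^2|d(\xi-\xi_j)|^2\big).\]
This metric is diagonal in a holomorphic coframe, and $\log W$ is pluriharmonic off $H$. The forms $\ddc\log A$ and $\ddc\log B$ are bounded by $C(\ell^{-2}|ds|^2+|dz|^2)$. So again $i\Theta(h_j)\le C\eta\otimes{\rm Id}$.

\medskip
\textit{Overlaps.} Let $L_0=\ep\re s$, and let $L_j=\log|\xi-\xi_j|$ for $j\ge1$. Call $j\ge0$ \textit{active} at a point if $L_j\le\min_iL_i+1$ there. If $0$ is active then $|\xi|\gtrsim\rho^\ep$. If some $j\ge1$ is active then $|\xi|\lesssim\rho^\ep$. Outside the cluster charts, we declare $0$ to be the only active index.

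We claim that there is $\kappa'>0$ such that, wherever two distinct indices $i,j$ are active,
\begin{equation}\label{eq:ov}
h_i=\big(1+O(\rho^{2\kappa'})\big)h_j\qquad\text{and}\qquad\min_k|\xi-\xi_k|\gtrsim\rho^N .
\end{equation}
If $i,j\ge1$, then $|\xi_i-\xi_j|\lesssim\min_k|\xi-\xi_k|$. By \eqref{eq:br},
\[W|\nabla_{s,z}(\xi_i-\xi_j)|\lesssim|\xi_i-\xi_j|^{1-c}\lesssim\rho^{(1-c)\ep_0},\]
and the claim follows. If $i=0$, then $|\xi|\asymp\rho^\ep$. So $W=|\xi|^{-c}(1+O(\rho^\ep))$ and $W|\nabla_{s,z}\xi_j|\lesssim\rho^\ep$, and the claim follows from Lemma \ref{lem:mod}.$a$.

Next, $h_j\asymp\om_D$ wherever $j$ is active. For $j\ge1$, use \eqref{eq:ov} and the identity
\[d(y-y_j)=e^{qs}\big(d(\xi-\xi_j)+q(\xi-\xi_j)ds\big),\]
or its vertical analogue, in which $W|\xi-\xi_j|\lesssim\rho^{(1-c)\ep}$. For $j=0$, we have $|f|\asymp|f_0|$ and $W(|\xi_k|+|\nabla_{s,z}\xi_k|)\lesssim\rho^\ep$ for all $k$. Hence $\om_D\asymp\om_{D_0}\asymp h_0$.

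\medskip
\textit{Gluing.} Let $\vartheta:\R\to[0,1]$ be smooth, with $\vartheta=0$ on $(-\infty,-1]$ and $\vartheta=1$ on $[0,\infty)$. Set
\[\chi_j=\prod_{i\ne j}\vartheta(L_i-L_j),\qquad\tilde u=\max_{j\text{ active}}\Big(\log\tr_\om h_j-|e^s|^{\kappa'}(1-\chi_j)\Big),\]
with $\chi_0=1$ outside the cluster charts. Changing determinations permutes the indices, so $\tilde u$ is well defined.

An index minimizing $L_j$ has $\chi_j=1$. By \eqref{eq:ov}, for $\rho$ small, an active index with $\chi_j=0$ is strictly below the maximum. An index with $\chi_j>0$ remains active nearby. So $\tilde u$ is locally the maximum of a fixed finite family of smooth functions.

If $j$ is active and $\chi_j\ne1$, then another index is active too. At such a point, the $\ddc$ of the correction term is bounded by $C\rho^{\kappa'}\sum_{i\ge0}|\partial L_i|^2$. By the second part of \eqref{eq:ov}, this is at most $\ddc\psi_0$, where
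\[\psi_0=C'\Big(|x|^\delta+|y|^\delta+\sum|y-y_j|^\delta+\sum|x-x_j|^\delta\Big)\]
with $\delta$ small and $C'$ large. The function $\psi_0$ is bounded and psh. Now \eqref{eq:CL} and Corollary \ref{cor:nc}.$a$ give $\Delta(\tilde u+\psi_0)\ge-C-C\tr_\om\eta$. Since $\tr_\om|dz|^2\le C$ and $|G|\lesssim\rho$, the function $u=\tilde u+\psi_0$ satisfies \eqref{eq:u}.
\end{proof}

\section{Proof of the Main Theorem}

Let $\pi:(U,0)\to(X,o)$ be a chart or a local uniformization, étale in codimension one. The pair $(U,\pi^*D)$ is klt. The current $\pi^*\om$ satisfies (MA) with $F$ pluriharmonic, since pluriharmonic functions extend across codimension two. By Theorem \ref{thm:pos}, it satisfies (P) once we compose $\pi$ with a suitable local embedding of $X$. So $(i)$ and $(ii)$ follow from Theorem \ref{thm:local}. The last assertion follows from Proposition \ref{prop:eq}, because a klt surface has only quotient singularities.

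\begin{proof}[Proof of Theorem \ref{thm:local}]
The normal crossing case is Corollary \ref{cor:nc}.$b$. Assume that $D$ is equisingular. As $\om^n\asymp\om_D^n$, it suffices to bound the function $u$ of Proposition \ref{prop:u} from above.

Since $\om\gtrsim\ome$, we have $u\le-N\log|G|$ for some $N$. Outside $Z$, the support of $D$ is smooth and $\om_D$ is locally conic. So $u$ is bounded near each point of $U\setminus Z$, by Lemma \ref{lem:sm}. To apply Proposition \ref{prop:sch}, we must compensate for the first term in \eqref{eq:u}.

The negative function $\psi_1=-(-\log\Psi)^{1/2}$ satisfies $\ddc\psi_1\gtrsim\ell^{-3/2}\gamma$. Proposition \ref{prop:sch}, applied to $u+C\psi_1$, gives a first bound $u\le C\ell^{1/2}$. The next lemma improves it.

\begin{lemm}\label{lem:end}
Assume that $u\le C\ell^\theta$ near $0$, with $0<\theta\le1/2$. After shrinking $U$, there is a smooth function $\psi$ on $U\setminus H$ such that
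\[\Delta\psi=-\ell^{-3/2}\tr_\om\gamma,\qquad0\le\psi\le C+C\sum_{1\le k\le2\ell}k^{\theta-3/2}.\]
\end{lemm}

Given the lemma, Proposition \ref{prop:sch} shows that $u-C\psi$ is bounded above near $0$. With $\theta=1/2$, we get $u\le C\log\ell$. We may then use the lemma again with $\theta=1/4$. This time $\psi$ is bounded, so $u$ is bounded above.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:end}]
Let $U'\Subset U$ be a small neighborhood of $0$, and let $\Omega\Subset U'\setminus H$ be a smoothly bounded domain. No constant below depends on $\Omega$. Take a partition of unity $(\chi_k)_{k\ge1}$, with $\chi_k$ supported in $\{k<\ell<k+2\}$. Solve
\[\Delta v_k=-\chi_k\tr_\om\gamma\ \text{ in }\Omega,\qquad v_k=0\ \text{ on }\partial\Omega,\]
and extend $v_k\ge0$ by zero. We will prove that
\begin{equation}\label{eq:goal}
v_k\le Ck^\theta\ \text{ everywhere},\qquad v_k\le C\ \text{ on }\{\ell\le k/2\}.
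\end{equation}
This suffices. Indeed, the solution of $\Delta\psi=-\ell^{-3/2}\tr_\om\gamma$ vanishing on $\partial\Omega$ is at most $\sum k^{-3/2}v_k$. As $\Omega$ exhausts $U'\setminus H$, these solutions increase to the required function.

\medskip
\textit{Reduction to one scale.} Fix $k$. For integers $0\le j\le k$, let $M_j=\sup_{\{\ell\le j\}}v_k$, with $M_0=0$. The function $b_k=\log(1+e^{\kappa k}\Psi)$ is psh. It satisfies $\ddc b_k\gtrsim\gamma$ on the support of $\chi_k$, and $0\le b_k\le C(1+k-j)$ on $\{\ell\ge j\}$. The maximum principle for $v_k+Cb_k$ on $\Omega\cap\{\ell>j\}$ gives
\begin{equation}\label{eq:max}\sup v_k\le M_j+C(1+k-j).\end{equation}
In particular $v_k\le Ck$.

We denote by $\Lambda$ any quantity of the form $\exp(Ck^\theta)$, where $C$ may change from line to line. By assumption, $\Lambda^{-1}\om_D\le\om\le\Lambda\om_D$ on $\{\ell\le k\}$. We claim that
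\begin{equation}\label{eq:step}M_j-M_{j-1}\le\Lambda e^{j-k}\qquad(1\le j\le k-3).\end{equation}
Summing gives $M_j\le1$ for $j\le k-C'k^\theta$. Together with \eqref{eq:max}, this implies \eqref{eq:goal}.

\medskip
\textit{Proof of \eqref{eq:step}.} Let $w=(v_k-M_{j-1})_+$. This function is Lipschitz, has compact support in $U\setminus H$, and is at most $Ck$. It vanishes on $\{\ell\le j-1\}$ and is subharmonic on $\{\ell<k\}$. We must bound it at a point $(x_0,y_0,z_0)$ where $j-1\le\ell\le j$. All integrals and gradients below are taken with respect to $\om$.

The function $b=|x|^{2/p}+|y|^{2/q}\asymp\rho^2$ satisfies $|\nabla b|^2\lesssim b\,\Delta b$. The definition of $\om_D$ shows that $\Delta b\ge\Lambda^{-1}$ on $\{\ell\le k\}$. Let $\phi$ be Lipschitz, with compact support in $\{j-1\le\ell\le k\}\setminus H$. Integration by parts gives $\int\phi^2\Delta b\lesssim\int|\phi||\nabla\phi||\nabla b|$. By Cauchy-Schwarz,
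\begin{equation}\label{eq:poin}\int\phi^2\le\Lambda e^{-2j}\int|\nabla\phi|^2 .\end{equation}

For $R>0$, set $\varpi=\min(1,(k-\ell)_+)\,e^{-|z-z_0|/R}$. By \eqref{eq:low}, $|\nabla\ell|^2\le\Lambda e^{2k}$ on $\{k-1\le\ell\le k\}$. By \eqref{eq:vol}, the integral of $e^{-2|z-z_0|/R}$ over this set is $O(e^{-4k}R^{2n-4})$. Since $w$ is subharmonic where $\varpi>0$,
\[\int|\nabla(\varpi w)|^2\le\int w^2|\nabla\varpi|^2\le CR^{-2}\int(\varpi w)^2+\Lambda e^{-2k}R^{2n-4}.\]
Insert this in \eqref{eq:poin} with $\phi=\varpi w$. Choose $R=\Lambda e^{-j}$ large enough to absorb the first term. We obtain
\[e^{2nj}\int(\varpi w)^2\le\Lambda e^{2(j-k)} .\]

Now use the coordinates $(e^{pj}x,e^{qj}y,e^j(z-z_0))$ and the metric $e^{2j}\om$. Consider a ball of small fixed radius around our point. On it, $\varpi\ge1/e$, and $w$ is harmonic where it is positive. By \eqref{eq:low}, the metric dominates $\Lambda^{-1}\ome$. By \eqref{eq:vol}, its volume density is bounded below and bounded in $L^r$. Lemma \ref{lem:mv} and Cauchy-Schwarz give $w(x_0,y_0,z_0)\le\Lambda e^{j-k}$, which is \eqref{eq:step}.
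\end{proof}

\section{The example of the cusp}

Let $D=(1-\beta)(y^2=x^3)$ in $\CC^2$. The pair is klt exactly when $\beta>1/6$. The two branches $y=\pm x^{3/2}$ are horizontal, and the adapted weights are as follows.
\[
\begin{array}{c|c|c|c}
\beta&(p,q)&D_0&\text{type}\\ \hline
1/6<\beta<5/6&\big(\frac4{6\beta-1},\frac6{6\beta-1}\big)&D&\text{stable}\\[1mm]
\beta=5/6&\big(1,\frac32\big)&D&\text{critical}\\[1mm]
5/6<\beta<1&\big(1,\frac1{2\beta-1}\big)&2(1-\beta)(y=0)&\text{product}
\end{array}
\]
The first range is the one studied in \cite{dBS}, and the last is that of the examples of \cite{dBE}.

Take $\beta=5/6$. By the Main Theorem, any Kähler-Einstein metric on a compact pair with this germ satisfies
\[
\om\asymp
\begin{cases}
\sqrt\ell\,|dx|^2+\dfrac{|d(y\mp x^{3/2})|^2}{\sqrt\ell\,|y^2-x^3|^{1/3}}&\text{if }|y|\le2|x|^{3/2},\\[4mm]
\sqrt\ell\,|dx|^2+\dfrac{|dy|^2}{\sqrt\ell\,|y|^{2/3}}&\text{otherwise.}
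\end{cases}
\]
Here $\ell\asymp-\log(|x|+|y|)$, and the sign is that of the nearest branch. The pair is invariant under weighted dilations. Yet, because of the factors $\ell^{\pm1/2}$, no metric that is homogeneous under these dilations is uniformly equivalent to $\om$.

Such metrics exist. Let $C\subset\PP^2$ be a curve of degree greater than $18$ whose singularities are nodes and ordinary cusps. Then $(\PP^2,\frac16C)$ is klt and $K_{\PP^2}+\frac16C$ is ample, so the pair has a Kähler-Einstein metric \cite{EGZ}. This metric is conic at the nodes and has the above behavior at the cusps.

\end{document}
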